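\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\ld}{\lambda}
\DeclareMathOperator{\diver}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
We give a short proof that a Laplace eigenfunction $\varphi_\ld$ on a smooth compact Riemannian manifold satisfies
$\sup_{B(x,r)}|\nabla\varphi_\ld|\le C\max\{\sqrt{\ld}/r,\sqrt{\ld}\}\sup_{B(x,r)}|\varphi_\ld|$
on every geodesic ball. This contains the theorem of Decio and Malinnikova, and is the bound conjectured by Donnelly and Fefferman. The proof iterates one three-ball inequality along a chain of nested balls. The only results it quotes are the doubling estimate for eigenfunctions and the interior estimate for elliptic equations.
\end{abstract}

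\title[A short proof of the Bernstein inequality]{A short proof of the local Bernstein inequality for eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $d$, without boundary, and let $\varphi_\ld$ satisfy
\begin{equation}\label{eigen}
\Delta_g\varphi_\ld+\ld\varphi_\ld=0\quad\text{on }M.
\end{equation}
In many estimates $\sqrt\ld$ does for $\varphi_\ld$ what the degree does for a polynomial. The basic example is the doubling estimate of Donnelly and Fefferman \cite[Theorem 4.2]{DF}: there are $r_0,C_0>0$, depending only on $(M,g)$, such that
\begin{equation}\label{doubling}
\sup_{B(x,2r)}|\varphi_\ld|\le e^{C_0\sqrt\ld}\sup_{B(x,r)}|\varphi_\ld|
\qquad\text{for all }x\in M,\ 0<r\le r_0.
\end{equation}
We take $r_0\le1$ so small that $3r_0$ is less than the injectivity radius.

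A complex polynomial $P$ of degree $N$ also satisfies Bernstein's inequality $\sup|P'|\le (N/r)\sup|P|$ on each disc of radius $r$. Donnelly and Fefferman \cite{DF2} conjectured that eigenfunctions obey the same inequality on geodesic balls, with the factor $C\sqrt\ld/r$. They proved this for $L^2$ norms, but the passage to suprema cost them a power of $\ld$ depending on the dimension. On surfaces, Dong \cite{Do} obtained the conjectured bound for $r\le\ld^{-1/4}$. In general dimension, Decio and Malinnikova \cite[Theorem 1]{DM} proved the following.

\begin{thmx}\label{dm}
Let $\varphi_\ld$ satisfy \eqref{eigen} with $\ld>1$, and let $\delta>0$. On every geodesic ball,
\[
\sup_{B(x,r)}|\nabla\varphi_\ld|\le C(M,g,\delta)\max\Big\{\frac{\sqrt\ld}{r},\ld\Big\}(\log\ld)^{2+\delta}\sup_{B(x,r)}|\varphi_\ld|.
\]
\end{thmx}

Le Balc'h \cite{LB} later used Carleman estimates to obtain the factor $C_\varepsilon\ld^{1/2+\varepsilon}/r$ for every $\varepsilon>0$. A proof of the conjecture itself has been announced by Decio, Malinnikova and Nazarov as work in progress, see \cite{De} and \cite[Section 1.2]{LB}. We have not seen their argument, so we cannot compare it with ours, and we claim no priority for the sharp statement.

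The purpose of this note is to give a short and elementary proof of Theorem \ref{dm}. The argument produces no logarithms, so we state the result in the stronger form.

\begin{theorem}\label{main}
Let $\varphi_\ld$ satisfy \eqref{eigen}. On every geodesic ball,
\begin{equation}\label{bernstein}
\sup_{B(x,r)}|\nabla\varphi_\ld|\le C(M,g)\max\Big\{\frac{\sqrt\ld}{r},\sqrt\ld\Big\}\sup_{B(x,r)}|\varphi_\ld|.
\end{equation}
\end{theorem}

\begin{remark}
The condition $\ld>1$ in Theorem \ref{dm}, which is implicit in \cite{DM}, makes the logarithm positive. The spectrum is discrete, so $\log\ld\ge c(M,g)>0$ for all such eigenvalues. Since also $\sqrt\ld\le\ld$, Theorem \ref{main} implies Theorem \ref{dm} for every radius and every $\delta>0$.
\end{remark}

Theorem \ref{main} follows from \eqref{doubling} and a local statement, in which the degree is replaced by a bound $N$ on the doubling index.

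\begin{theorem}\label{local}
Let $0<r\le r_0$, $N\ge1$ and $0\le\ld\le N^2/r^2$. Suppose that $\Delta_gu+\ld u=0$ in a neighborhood of $\overline{B(x,2r)}$ and that
\[
\sup_{B(x,2r)}|u|\le e^N\sup_{B(x,r)}|u|.
\]
Then, with $C=C(M,g)$,
\begin{align}
\sup_{B(x,(1+\frac1{2N})r)}|u|&\le C\sup_{B(x,r)}|u|,\label{growth}\\
\sup_{B(x,r)}|\nabla u|&\le \frac{CN}{r}\sup_{B(x,r)}|u|.\label{gradient}
\end{align}
\end{theorem}

\subsection*{Plan of the paper}
In Section \ref{sloc} we prove two lemmas and then Theorem \ref{local}. Section \ref{seigen} contains the deduction of Theorem \ref{main}.

\subsection*{Notation}
We write $d_g$ for the Riemannian distance, $B(x,r)$ for the open geodesic ball, and $|\cdot|$ for the volume of a ball or the area of a sphere. Functions are real-valued; for complex eigenfunctions, apply Theorem \ref{main} to the real and imaginary parts. The constants $C,C_0,C_1,C_2$, and those implied by $O(\cdot)$, are positive and depend only on $(M,g)$. The numbered ones are fixed, while $C$ may differ at each occurrence.

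\section{Local solutions}\label{sloc}

The proof in \cite{DM} lifts $\varphi_\ld$ to a harmonic function and controls its frequency. It then approximates this function by a solution of an equation with analytic coefficients, using bounds for the Green function, and estimates the holomorphic extension of the approximation by a harmonic majorant. Of these tools we keep only the frequency computation, in a crude form.

The idea is as follows. Suppose that $|u|\le1$ in a ball of radius $\rho$, and that $u$ grows at exponential rate at most $\tau\approx1/h$ across a surrounding shell of width $s$. Logarithmic convexity of $L^2$ norms gives almost the same rate across the inner half of the shell. Returning from $L^2$ to $L^\infty$ costs a power of $\rho/h$, but this hardly changes the rate when $s/h$ is much larger than $\log(\rho/h)$. We therefore halve the shell repeatedly, while shrinking the ball towards the point where we want the estimate. The losses in the rate form a convergent series.

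That the passage from $L^2$ to $L^\infty$ is cheaper on smaller balls is also the key observation of \cite{LB}, where it is remarked that the method gives a power of $\log\ld$ and can be iterated to reduce the loss further. Here the use of thin shells makes the total loss bounded. For three-ball inequalities in the supremum norm for harmonic functions, see \cite{KM}.

We use two standard facts. First, if $\Delta_gu+\ld u=0$ in $B(z,h)$, where $h\le r_0$ and $0\le\ld\le h^{-2}$, then
\begin{equation}\label{interior}
|u(z)|^2+h^2|\nabla u(z)|^2\le Ch^{-d}\int_{B(z,h)}u^2.
\end{equation}
This is the interior estimate \cite[Theorems 8.17 and 8.32]{GT}, applied after rescaling normal coordinates to the unit ball.

Second, fix $y\in M$ and put
\[
S_t=\partial B(y,t),\qquad \nu=\nabla d_g(y,\cdot),\qquad \mu=\diver\nu,\qquad X=d_g(y,\cdot)\,\nu .
\]
We write $f_\nu$ for the derivative of $f$ along $\nu$. In normal coordinates at $y$ we have $X=\sum x_i\partial_i$, and $\mu=(d-1)/t+(\log\sqrt{\det g})_\nu$ on $S_t$. Hence, for $0<t\le2r_0$, we have $|S_t|\le Ct^{d-1}$, $|B(y,t)|\le Ct^d$, and
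\begin{equation}\label{geometry}
|\nabla X|\le C,\qquad |\mu|\le C/t,\qquad |\mu_\nu|\le C/t^2\qquad\text{on }S_t.
\end{equation}
For a solution $u$ we set
\[
H(t)=\int_{S_t}u^2,\qquad I(t)=\int_{B(y,t)}u^2,\qquad F(t)=\log H(t).
\]

\subsection{A lemma on logarithmic convexity}
The following is the classical computation behind the monotonicity of the frequency, due to Agmon \cite{Ag}, Almgren \cite{Al}, and Garofalo and Lin \cite{GL}. We give the proof in full.

\begin{lemma}\label{convex}
Let $\ld\ge0$ and $0<t\le2r_0$. If $\Delta_gu+\ld u=0$ near $\overline{B(y,t)}$ and $H(t)>0$, then
\[
F''(t)\ge-\frac{C_1}{t}\Big(|F'(t)|+\frac1t+\frac{\ld I(t)}{H(t)}\Big).
\]
\end{lemma}

\begin{proof}
Let $E=(|H'|+H/t+\ld I)/t$. We must show that $HH''-(H')^2\ge-CHE$. Put $q=|\nabla u|^2-\ld u^2$ and
\[
D(t)=\int_{B(y,t)}q=\int_{S_t}uu_\nu ,
\]
where the second equality is Green's formula. Since $\frac{d}{dt}\int_{S_t}f=\int_{S_t}(f_\nu+\mu f)$ for smooth $f$, we have by \eqref{geometry}
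\begin{equation}\label{Hder}
H'=2D+\int_{S_t}\mu u^2,\qquad H''=2D'+2\int_{S_t}\mu uu_\nu+O(H/t^2).
\end{equation}
The equation for $u$ gives Rellich's identity
\[
\diver\big(qX-2\langle X,\nabla u\rangle\nabla u\big)=q\diver X-2\langle\nabla_{\nabla u}X,\nabla u\rangle .
\]
Integrate it over $B(y,t)$. The left side gives $t\int_{S_t}(q-2u_\nu^2)$. The right side is $O(|\nabla u|^2+\ld u^2)$, so its integral is $O(D+2\ld I)$, which is $O(tE)$ by the first formula in \eqref{Hder}. Thus $D'=\int_{S_t}q=2\int_{S_t}u_\nu^2+O(E)$. Substituting into \eqref{Hder} and completing the square, we obtain
\[
H''=\int_{S_t}w^2+O(E),\qquad\text{where } w=2u_\nu+\tfrac12\mu u .
\]
Finally, $\int_{S_t}uw=H'+O(H/t)$, so the Cauchy--Schwarz inequality gives
\[
H\int_{S_t}w^2\ge (H')^2-C|H'|H/t\ge (H')^2-CHE. \qedhere
\]
\end{proof}

\subsection{A lemma on three balls}

\begin{lemma}\label{three}
Let $0<2h\le s\le\rho\le r_0$, $0\le\ld\le h^{-2}$ and $\tau\ge1/h$. Suppose that $\Delta_gu+\ld u=0$ near $\overline{B(y,\rho+s)}$ and that
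\[
|u|\le1\ \text{ in }B(y,\rho),\qquad |u|\le e^{\tau s}\ \text{ in }B(y,\rho+s).
\]
Then $|u|\le e^{\tilde\tau s/2}$ in $B(y,\rho+s/2)$, where
\[
\tilde\tau=\tau\exp\Big(C_2\Big(\frac s\rho+\frac hs\log\frac\rho h\Big)\Big).
\]
\end{lemma}

\begin{proof}
We compare $F$ with a slightly concave function. Let $K=4C_1$, and define $\psi$ on $[\rho,\rho+s]$ by $\psi(\rho)=0$ and $\psi'(t)=2\tau e^{K(\rho+s-t)/\rho}$. Then $\psi\ge0$ and
\[
2/h\le2\tau\le\psi'\le2\tau e^{Ks/\rho},\qquad \psi''=-K\psi'/\rho .
\]
Let $A$ be the maximum of $He^{-\psi}$ on $[\rho,\rho+s]$, attained at $t_*$. Since $e^\psi\le\frac h2(e^\psi)'$, for every $t$ in this interval we have
\begin{equation}\label{Ibound}
I(t)\le|B(y,\rho)|+A\int_\rho^te^{\psi}\le\Big(|B(y,\rho)|+\frac{hA}2\Big)e^{\psi(t)}.
\end{equation}

We claim that $hA\le C\rho^d$. If $t_*$ is an endpoint, the two bounds on $u$ and the inequality $\psi(\rho+s)\ge2\tau s$ give $A\le|S_{t_*}|\le C\rho^{d-1}$, and the claim follows because $h\le\rho$. Suppose now that $t_*$ is an interior point and that $hA>2|B(y,\rho)|$. Then $H(t_*)>0$, and \eqref{Ibound} gives $I(t_*)\le hH(t_*)$. So at $t_*$ we have
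\[
F'=\psi',\qquad F''\le\psi'',\qquad \frac1{t_*}\le\frac1h\le\psi',\qquad \frac{\ld I}{H}\le\frac1h\le\psi' .
\]
Lemma \ref{convex} now yields $F''\ge-3C_1\psi'/\rho>\psi''$ at $t_*$. This contradiction proves the claim.

By the claim and \eqref{Ibound}, $I(t)\le C\rho^de^{\psi(t)}$ on $[\rho,\rho+s]$. Let $z\in B(y,\rho+s/2)$. Since $s/2+h\le s$, estimate \eqref{interior} gives
\[
|u(z)|^2\le Ch^{-d}I(\rho+s/2+h)\le C(\rho/h)^d\exp\big(\tau e^{Ks/\rho}(s+2h)\big).
\]
As $\rho/h\ge2$ and $\tau h\ge1$, the logarithm of the right side is at most
\[
\tau e^{Ks/\rho}\Big(s+Ch\log\frac\rho h\Big)\le\tau s\exp\Big(K\frac s\rho+C\frac hs\log\frac\rho h\Big).
\]
This is at most $\tilde\tau s$ if we take $C_2=\max\{K,C\}$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
We may assume that $\sup_{B(x,r)}|u|=1$. Choose the integer $J\ge0$ with $N\le2^J<2N$ and put $h=2^{-J}r$. Then $r/(2N)<h\le r/N$, and in particular $\ld\le h^{-2}$. It is enough to prove that
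\begin{equation}\label{goal}
|u|\le C\ \text{ in }B(p,h)\qquad\text{for every }p\in B(x,r).
\end{equation}
Indeed, these balls cover $B(x,r+h)$, which gives \eqref{growth}. Moreover, \eqref{goal} and \eqref{interior} give $|\nabla u(p)|\le C/h$, which is \eqref{gradient}.

Fix $p\in B(x,r)$. For $0\le j\le J$ put
\[
s_j=2^jh,\qquad \rho_j=\min\{4^jh,r\},
\]
and let $y_j$ be the point of the minimizing geodesic from $p$ to $x$ at distance $\min\{\rho_j,d_g(p,x)\}$ from $p$. Then $s_j\le\rho_j$, $s_J=\rho_J=r$ and $y_J=x$. Since $d_g(y_{j-1},y_j)\le\rho_j-\rho_{j-1}$, we have
\begin{equation}\label{nested}
B(y_{j-1},\rho_{j-1}+s)\subset B(y_j,\rho_j+s)\qquad\text{for }s\ge0,\ 1\le j\le J.
\end{equation}
In particular $B(y_j,\rho_j+s_j)\subset B(x,2r)$, and $|u|\le1$ in $B(y_j,\rho_j)\subset B(x,r)$.

Define $\tau_J=1/h$ and $\tau_{j-1}=\tau_je^{C_2\varepsilon_j}$ for $1\le j\le J$, where
\[
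0<\varepsilon_j=\frac{s_j}{\rho_j}+\frac h{s_j}\log\frac{\rho_j}h\le2^{-j}+2^{j-J}+j2^{-j}\log4 .
\]
We show by downward induction on $j$ that
\begin{equation}\label{induction}
|u|\le e^{\tau_js_j}\quad\text{in }B(y_j,\rho_j+s_j).
\end{equation}
For $j=J$ this follows from the hypothesis, since $\tau_Js_J=2^J\ge N$. If \eqref{induction} holds for some $j\ge1$, then Lemma \ref{three} applies with $(y,\rho,s,\tau)=(y_j,\rho_j,s_j,\tau_j)$. It gives $|u|\le e^{\tau_{j-1}s_{j-1}}$ in $B(y_j,\rho_j+s_{j-1})$, and by \eqref{nested} this implies \eqref{induction} for $j-1$.

Now $\sum_{j=1}^J\varepsilon_j\le1+2+2\log4<6$, so $\tau_0s_0=\tau_0h\le e^{6C_2}$. Also $\rho_0=s_0=h$ and $d_g(p,y_0)\le h$, so $B(p,h)\subset B(y_0,\rho_0+s_0)$. Thus \eqref{induction} with $j=0$ gives \eqref{goal}. \qed

\section{The inequality for eigenfunctions}\label{seigen}

\begin{proof}[Proof of Theorem \ref{main}]
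If $\ld=0$, then $\varphi_\ld$ is constant. Otherwise $\ld$ is at least the first positive eigenvalue of $M$, so
\[
N=\max\{1,\sqrt\ld,C_0\sqrt\ld\}\le C\sqrt\ld .
\]
Let first $r\le r_0$. Since $r_0\le1$, we have $\ld\le N^2/r^2$. By \eqref{doubling}, Theorem \ref{local} applies to $u=\varphi_\ld$ with this $N$, and \eqref{gradient} gives \eqref{bernstein}.

Let now $r>r_0$ and $p\in B(x,r)$. Take $y$ on a minimizing geodesic from $p$ to $x$, at distance $\min\{r_0,d_g(p,x)\}$ from $p$. Then $p\in\overline{B(y,r_0)}$ and $B(y,r_0)\subset B(x,r)$. The first case, applied to $B(y,r_0)$, gives
\[
|\nabla\varphi_\ld(p)|\le\frac{C\sqrt\ld}{r_0}\sup_{B(x,r)}|\varphi_\ld| .
\]
Since $r_0$ depends only on $(M,g)$, this proves \eqref{bernstein}.
\end{proof}

\end{document}
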